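\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\numberwithin{equation}{section}

\newcommand{\enuma}[1]{\begin{enumerate}[\textup{(}a\textup{)}] #1 \end{enumerate}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\mf}{\mathfrak}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\cW}{\mathcal W}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\fin}{\mathrm{fin}}
\newcommand{\inp}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Poles of intertwining operators]{Graded Hecke algebras and\\ poles of intertwining operators}
\author{Claude}
\date{Autonomous unpublished manuscript}
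\subjclass[2020]{22E50, 11F70, 20C08}
\maketitle

\begin{abstract}
The standard intertwining operators of a reductive $p$-adic group depend rationally on the inducing data. For generic representations of quasi-split groups, a conjecture of Casselman and Shahidi predicts that their denominators are Langlands--Shahidi L-factors. We prove this for every quasi-split group over a $p$-adic field, including the exceptional groups.

To a generic supercuspidal representation we attach a complex reductive group, which replaces the centralizer of its Langlands parameter. The geometric graded Hecke algebra of that group acts on families of Whittaker functions, and the conjecture becomes a statement about homology classes in Springer fibres.

We deduce Kim's hypothesis on normalized intertwining operators at all finite places. We also show that every completed Langlands--Shahidi L-function over a number field has only finitely many poles.
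\end{abstract}

\tableofcontents

\section*{Introduction}

Let $G$ be a quasi-split connected reductive group over a finite extension $F$ of $\Q_p$. Take a maximal parabolic subgroup $P=MN$ and an irreducible generic representation $\sigma$ of $M$. The standard intertwining operator
\[
J(s)\colon I_P^G(\sigma_s)\longrightarrow I_{\bar P}^G(\sigma_s)
\]
is meromorphic in $s\in\C$. Its poles matter for the reducibility of induced representations and for the residues of Eisenstein series. The group ${}^LM$ acts on the Lie algebra dual to $N$ by a sum of representations $r_1,\ldots,r_m$, and Shahidi \cite{Sha3} has defined L-factors $L(s,\sigma,r_i)$. We put
\[
\tilde J(s)=\prod\nolimits_{i=1}^m L(is,\sigma,r_i)^{-1}\,J(s).
\]
The holomorphy conjecture of Casselman and Shahidi, which goes back to \cite{CaSh}, says that $\tilde J(s)$ is entire when $\sigma$ is tempered.

The difficulty lies in the half-plane $\Re(s)<0$. One can factor $J(s)$ into rank one operators for the supercuspidal support of $\sigma$, but those have far more poles than the L-factors. The Whittaker functional shows that the superfluous poles cancel on the generic constituent. It gives no information about the other constituents. The goal of this paper is to control these as well.

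\begin{thmintro}\label{thm:A} {\rm [see Theorems \ref{thm:tempered} and \ref{thm:generic}]}
\enuma{
\item For every irreducible generic representation $\sigma$ of $M$, the operator $\tilde J(s)$ is entire.
\item If $\sigma$ is tempered, then $\tilde J(s)\neq0$ for all $s\in\C$. Thus $\prod_i L(is,\sigma,r_i)$ has exactly the poles of $J(s)$, with the same orders.
\item For arbitrary generic $\sigma$, $\tilde J(s)\neq 0$ at every point where $\prod_i L(1+is,\sigma,r_i)$ is finite.
}
\end{thmintro}

There is no restriction on $p$, and we use neither types nor a local Langlands correspondence.

Part (c) is what is needed to pass from partial to completed L-functions in the Langlands--Shahidi method. Let $\pi$ be a globally generic unitary cuspidal representation of a maximal Levi subgroup of a quasi-split group over a number field.

\begin{thmintro}\label{thm:B} {\rm [see Theorem \ref{thm:global}]}
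\enuma{
\item For every finite place $v$ and every $i$, the factor $L(s,\pi_v,r_i)$ is holomorphic for $\Re(s)\geq1$.
\item For every finite place $v$, the normalized intertwining operator of $\pi_v$ is holomorphic and nonzero for $\Re(s)\geq0$.
\item The completed L-functions $L(s,\pi,r_i)$ have finitely many poles in $\C$.
}
\end{thmintro}

Part (b), for $\Re(s)\geq 1/2$, is the non-archimedean part of the hypothesis known as Kim's Assumption A. We do not treat that hypothesis at archimedean places, and part (c) does not require it there.

We now outline the proof. It shares features with the method of Aubert, Moussaoui and Solleveld \cite{AMS}, which builds on \cite{Lus}. They attach a graded Hecke algebra to the centralizer of a cuspidal Langlands parameter, and they obtain its modules from the equivariant homology of Springer fibres. For a generic supercuspidal representation $\tau$ of a Levi subgroup of an exceptional group, we have no suitable parameter at our disposal. In Section \ref{sec:factors} we show that the identity component of its centralizer can nevertheless be recovered, up to isogeny: the poles of the L-factors of $\tau$ form the root system of a complex reductive group $H$.

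In Section \ref{sec:Hecke} we consider the holomorphic families of Whittaker functions in the representations induced from unramified twists of $\tau$. They form lattices, one for each Weyl chamber of $H$. The homology of a Steinberg variety of $H$ acts on these lattices by divided difference operators. Theorem \ref{thm:restrict} gives a geometric criterion for one lattice to be contained in another, after restriction to a subspace of the twisting parameters. In Section \ref{sec:intertwining} we verify that criterion with an $\mf{sl}_2$-triple, which yields Theorem \ref{thm:A}. Section \ref{sec:global} contains the global results and Section \ref{sec:examples} gives examples.

The relation with earlier work is as follows. Theorem \ref{thm:A} is due to Shahidi for supercuspidal $\sigma$ \cite[\S7]{Sha3}, and for general linear groups it goes back to M\oe glin and Waldspurger \cite{MoWa1}. Casselman and Shahidi \cite{CaSh} derived the holomorphy from additional hypotheses on standard modules. Luo \cite{Luo} proved the conjecture for quasi-split groups of classical type. To our knowledge it has remained open for the exceptional groups.

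The generalized injectivity conjecture from \cite{CaSh} was proven in many cases by Dijols \cite{Dij} and in general by Solleveld \cite{Sol}, who also reduces to geometric graded Hecke algebras. It says that the generic constituent of a standard module lies in the socle. That does not imply Theorem \ref{thm:A} directly, because the socle can have other constituents.

We rely on the theorem of Heiermann and Opdam \cite{HeOp} about tempered L-factors. The idea of relating Whittaker functions to classes in the homology of flag varieties comes from Reeder's work on Iwahori-spherical representations \cite{Ree}. The basis argument in Proposition \ref{prop:action} is of the kind used for quiver Hecke algebras \cite{VaVa}. The passage from holomorphy to nonvanishing is due to Zhang \cite{Zha}.

Kim \cite{Kim} verified his hypothesis in many cases, and it is assumed in \cite{GeSh}. The global arguments in Section \ref{sec:global} follow \cite{Sha2}; see \cite{GeLa} for related results about partial L-functions. What is new in Theorem \ref{thm:B} is that it covers all quasi-split groups and all ramified finite places.

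\section{Local factors}\label{sec:factors}

\subsection{The Langlands--Shahidi method} \

We identify $F$-groups with their groups of $F$-points. All Levi subgroups contain a fixed maximal split torus. For a Levi subgroup $M$ we write $\mf a_M^*=X^*(M)\otimes_\Z\R$, and we fix compatible Weyl group invariant inner products on these spaces. The twist of $\sigma$ by the unramified character attached to $z\in\mf a^*_M\otimes\C$ is denoted $\sigma_z$. Parabolic induction is normalized. We realize all the $I_P^G(\sigma_z)$ on one vector space, by restriction to a good maximal compact subgroup. Holomorphy in $z$ refers to this realization, on the vectors fixed by any given compact open subgroup. A \emph{unit} is a holomorphic function without zeros on the domain under consideration.

Fix a Whittaker datum for $G$. We call an irreducible $M$-representation $\sigma$ generic if $I_P^G(\sigma)$ has a nonzero Whittaker functional. By Rodier's theorem this means that $\sigma$ is generic for the corresponding Whittaker datum of $M$, and then the functional is unique up to scalars. Every Whittaker datum of $M$ arises from one of $G$.

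The space $\mf a_M^*$ is spanned by the cocharacters of $Z(M^\vee)^{\mathbf W_F}$. Let $\Sigma_M$ be the set of nonzero weights of the identity component of that group on $\mathrm{Lie}(G^\vee)$. We regard them as linear forms on $\mf a_M^*$. Let $r_b$ be the representation of ${}^LM$ on the weight space of $b\in\Sigma_M$. The parabolic subgroups $P$ with Levi factor $M$ correspond to the chambers of the hyperplane arrangement defined by $\Sigma_M$. We write $\Sigma(P)$ for the set of weights that are positive on the chamber of $P$, and $\Sigma(P'|P)=\Sigma(P)\setminus\Sigma(P')$. When $P$ is maximal,
\[
\Sigma(P)=\{b_1,2b_1,\ldots,mb_1\},\qquad r_i=r_{ib_1},\qquad s=b_1(z).
\]

For generic $\sigma$, Shahidi has defined factors $\gamma(s,\sigma,r_b)$ and $L(s,\sigma,r_b)$. We suppress the additive character. We choose between $r_b$ and its contragredient in such a way that, for unramified data, the intertwining operator $J_{P'|P}(\sigma_z)$ acts on spherical vectors as
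$\prod_{b\in\Sigma(P'|P)}L(b(z),\sigma,r_b)/L(1+b(z),\sigma,r_b)$.
Twisting $\sigma$ by $z$ shifts the variable $s$ by $b(z)$. We will use the following published results.

\begin{enumerate}[(F1)]
\item \cite[\S3]{Sha1}, \cite[Theorem 3.5]{Sha3}. There is an entire, nowhere vanishing family $\Omega_P(z)$ of Whittaker functionals on $I_P^G(\sigma_z)$. Up to a unit,
\[
\Omega_{P'}(z)\circ J_{P'|P}(\sigma_z)=\prod\nolimits_{b\in\Sigma(P'|P)}\gamma(b(z),\sigma,r_b)^{-1}\,\Omega_P(z).
\]
\item \cite[Theorem 3.5]{Sha3}. If $\sigma$ is a subquotient of a representation parabolically induced from a generic representation $\omega$ of $M_0\subset M$, then $\gamma(s,\sigma,r_b)=\prod_{b'}\gamma(s,\omega,r_{b'})$. Here $b'$ runs through the elements of $\Sigma_{M_0}$ that restrict to $b$.
\item \cite[\S7]{Sha3}. For tempered $\sigma$, $L(s,\sigma,r_b)^{-1}$ is by definition the polynomial in $q_F^{-s}$ with constant term $1$ that has the same zeros as $\gamma(s,\sigma,r_b)$. Up to a unit,
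\[
\gamma(s,\sigma,r_b)=L(1-s,\sigma,r_{-b})/L(s,\sigma,r_b).
\]
\item \cite{HeOp}. For tempered $\sigma$, $L(s,\sigma,r_b)$ is holomorphic for $\Re(s)>0$.
\item \cite{HeMu,HeOp}. Every generic $\sigma$ has the form $I_Q^M(\sigma_{0,\mu})$ with $\sigma_0$ generic and tempered and $\mu$ real. By definition $L(s,\sigma,r_b)=\prod_{b'}L(s+b'(\mu),\sigma_0,r_{b'})$, with $b'$ as in (F2).
\end{enumerate}
We also use that $I_P^G(\sigma_z)$ is irreducible for $z$ in a dense open set \cite[\S VI.8]{Ren}, and the product formula for the operators $J_{P'|P}$ \cite[\S IV.3]{Wal}. For any $P,P'$ we put
\[
\tilde J_{P'|P}(\sigma_z)=\prod\nolimits_{b\in\Sigma(P'|P)}L(b(z),\sigma,r_b)^{-1}\,J_{P'|P}(\sigma_z).
\]

\subsection{Root systems} \

Let $\tau$ be a unitary generic supercuspidal representation of a Levi subgroup $M_0$. For $b\in\Sigma_{M_0}$, let $M_b\supset M_0$ be the Levi subgroup with $\mf a^*_{M_b}=\ker b$. We define
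\[
R=\{\beta\in\Sigma_{M_0}: L(s,\tau,r_\beta)\text{ has a pole at }s=0\}.
\]
The following is contained in \cite[\S7 and Theorem 8.1]{Sha3}.

\begin{enumerate}[(F1)]\setcounter{enumi}{5}
\item All poles of $L(s,\tau,r_b)$ are purely imaginary, and $\tilde J_{Q'|Q}(\tau_z)$ is entire. We have $R=-R$, each ray contains at most one element of $R$, and the poles that define $R$ are simple.

For $z\in\mf a^*_{M_0}$ with $b(z)\neq0$, the representation of $M_b$ induced from $\tau_z$ is reducible if and only if $\beta(z)=1$ for some $\beta\in R\cap\R b$. In that case its generic constituent is essentially square-integrable.

For $\beta\in R$, the representation of $M_\beta$ induced from $\tau$ is irreducible, and $N_{M_\beta}(M_0)/M_0$ has a nontrivial element $s_\beta$ which fixes $\tau$.
\end{enumerate}
The element $s_\beta$ acts on $\mf a_{M_0}^*$ as the orthogonal reflection in $\ker\beta$. We write it as $z\mapsto z-\beta(z)\beta^\vee$. By (F3) and (F6), $\gamma(s,\tau,r_b)$ has the same zeros and poles on the real axis as
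\begin{equation}\label{eq:gamma}
s/(s-1)\quad\text{if }b\in R,\qquad\qquad 1\quad\text{if }b\notin R.
\end{equation}
The description by reducibility shows that $R$ is stable under the stabilizer of $\tau$ in $N_G(M_0)/M_0$, in particular under all the $s_\beta$. It is not clear from this that the lengths of the elements of $R$ are in the right proportions. Conditions of that kind are studied in \cite{HeOp}. We recover them from the main result of that paper.

\begin{prop}\label{prop:roots}
$R$ is a reduced integral root system in its linear span.
\end{prop}
\begin{proof}
The set $R$ is finite, reduced and stable under its reflections. It suffices to prove integrality for two non-orthogonal simple roots $\alpha,\beta$. Put $a=-\inp{\beta}{\alpha^\vee}>0$ and $a'=-\inp{\alpha}{\beta^\vee}>0$. The reflections stabilize the lattice $X^*(M_0)$, so $aa'\in\{1,2,3\}$.

Let $\sigma$ be the generic constituent of the representation of $M_\alpha$ induced from $\tau_{\alpha^\vee/2}$. By (F6) it is essentially square-integrable. Its central character is unitary, so it is tempered. Let $b$ be the restriction of $\beta$ to $\ker\alpha$. By (F2) and \eqref{eq:gamma}, $\gamma(s,\sigma,r_b)$ has the same real zeros and poles as
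\[
\prod_{t\in\R:\ \beta+t\alpha\in R}\ \frac{s-a/2+t}{s-a/2+t-1}.
\]
The factor with $t=0$ vanishes at $s=a/2>0$. By (F3) and (F4) the product does not vanish there. Hence the factor with $t=1$ occurs, which means that $\alpha+\beta\in R$.

The positive roots in the span of $\alpha$ and $\beta$ are $\alpha$, $\beta$, $\beta+a\alpha$, $\alpha+a'\beta$ and, when $aa'=3$, also $2\beta+a\alpha$ and $2\alpha+a'\beta$. As $\alpha+\beta$ is among them, $a=1$ or $a'=1$. So $a$ and $a'$ are both integers.
\end{proof}

We choose a connected complex reductive group $H$, with a maximal torus $T$, such that $X_*(T)\otimes\Q=X^*(M_0)\otimes\Q$ and the root system of $(H,T)$ is $R$. Thus $\mf t=\mathrm{Lie}(T)=\mf a^*_{M_0}\otimes\C$. Our inner product extends to an invariant bilinear form on $\mf h=\mathrm{Lie}(H)$.

For a Levi subgroup $M\supset M_0$, the same construction produces the roots $R^M\subset R$ that vanish on $\mf a_M^*$, and the corresponding Levi subalgebra $\mf h^M\subset\mf h$. The group $H$ plays the part of the identity component of the group $G_\phi$ from \cite[\S3]{AMS}.

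\section{Graded Hecke algebras and Whittaker functions}\label{sec:Hecke}

In this section $\tau$ is as above and $\lambda\in\mf a^*_{M_0}$ is fixed. Let $W_\lambda$ be the stabilizer of $\lambda$ in the Weyl group of $R$. It is generated by the $s_\beta$ with $\beta(\lambda)=0$. Let $\cO$ be the ring of germs of holomorphic functions at $0\in\mf t$, and let $\cK$ be its quotient field.

\subsection{Whittaker lattices} \

Let $Q$ be a parabolic subgroup with Levi factor $M_0$. A germ $f$ of a holomorphic section $z\mapsto f(z)\in I_Q^G(\tau_{\lambda+z})$ determines a function
\[
G\to\cO,\qquad g\mapsto\big(z\mapsto\Omega_Q(\lambda+z)(g\cdot f(z))\big).
\]
These functions form an $\cO$-module $\cW_Q$. It does not depend on the choice of $\Omega_Q$, which is unique up to a unit. The algebra $\cK\rtimes W_\lambda$ acts on $\cK$, and hence on all functions $G\to\cK$. For $\beta\in R$ with $\beta(\lambda)=0$ we put $\partial_\beta=\beta^{-1}(1-s_\beta)$.

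\begin{lem}\label{lem:lattices}
\enuma{
\item $\cW_Q$ depends only on the Weyl chamber $C$ of $R$ that contains the chamber of $Q$. We denote it by $\cW_C$.
\item $u\cW_C=\cW_{uC}$ for $u\in W_\lambda$.
\item Let $C,C'$ be adjacent Weyl chambers, and let $\beta$ be the root that is positive on $C$ and negative on $C'$.
\begin{itemize}
\item If $\beta(\lambda)\notin\{-1,0,1\}$, then $\cW_C=\cW_{C'}$.
\item If $\beta(\lambda)=1$, then $\beta\cW_C\subset\cW_{C'}\subset\cW_C$.
\item If $\beta(\lambda)=0$, then $\cW_C=\cW_{C'}$ and $\partial_\beta\cW_C\subset\cW_C$.
\end{itemize}
}
\end{lem}
\begin{proof}
(a) Let $Q,Q'$ be adjacent. By (F6), $\tilde J_{Q'|Q}(\tau_{\lambda+z})$ maps holomorphic sections to holomorphic sections. By (F1) and (F3) it multiplies the associated Whittaker functions by a unit times
\[
\prod\nolimits_{b\in\Sigma(Q'|Q)}L(1-b(\lambda+z),\tau,r_{-b})^{-1}.
\]
By (F6) this product is a unit at $z=0$, unless $\Sigma(Q'|Q)$ contains a root $\beta\in R$ with $\beta(\lambda)=1$. In that case it is a unit times $\beta(z)$. So $\cW_Q\subset\cW_{Q'}$ in the first case, and $\beta\cW_Q\subset\cW_{Q'}$ in the second. The same holds with $Q$ and $Q'$ interchanged. In particular $\cW_Q=\cW_{Q'}$ if the wall between them is not a wall of $R$.

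(b) Left translation by a representative of $u$ gives a holomorphic family of isomorphisms $I_Q^G(\tau_{\lambda+z})\to I_{uQ}^G(\tau_{\lambda+uz})$. By uniqueness it matches the Whittaker functionals up to a unit.

(c) The proof of (a) gives everything except the claim about $\partial_\beta$. Suppose that $\beta(\lambda)=0$. Choose $Q$ in $C$ such that $\ker\beta$ is a wall of its chamber. Take $W\in\cW_C$. By (b), $W-s_\beta W$ lies in $\cW_C$, say it comes from the section $f$. It vanishes on $\ker\beta$.

For $z\in\ker\beta$, the representation $I_Q^G(\tau_{\lambda+z})$ is induced from an unramified twist of one irreducible representation of $M_\beta$, by (F6). So it is irreducible for $z$ in a dense subset of $\ker\beta$. At such points a vector is determined by its Whittaker function. Hence $f$ vanishes on $\ker\beta$, and $f/\beta$ is holomorphic.
\end{proof}

\subsection{Geometric operators} \

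Put
\[
H_0=Z_H(\lambda),\qquad V=\{x\in\mf h:[\lambda,x]=-x\}.
\]
The group $H_0$ is connected and reductive, with Lie algebra $\mf h_0$ and Weyl group $W_\lambda$. It has finitely many orbits in $V$ \cite{Vin}. A Weyl chamber $C$ determines a Borel subgroup $B_C\supset T$ of $H_0$. It also determines a $B_C$-stable subspace $V_C\subset V$, spanned by the root spaces in $V$ whose roots are positive on $C$. For chambers $C,D$ and $e\in V$ we consider the varieties
\begin{align*}
X_C&=H_0/B_C,\\
X_{C,e}&=\{gB_C\in X_C: e\in\Ad(g)V_C\},\\
Z_{D,C}&=\{(x,gB_C)\in V_D\times X_C: x\in\Ad(g)V_C\}.
\end{align*}
By $H_*^T$ we mean equivariant Borel--Moore homology with complex coefficients. It is a module over $\C[\mf t]$.

The variety $X_{C,e}$ is a union of connected components of the variety of Borel subalgebras of $\mf h$ that contain $\lambda$ and $e$. Hence \cite{KaLu,DLP}
\begin{equation}\label{eq:odd}
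H_{\mathrm{odd}}(X_{C,e})=0.
\end{equation}
These are the varieties that underlie the standard modules in \cite[\S1]{AMS}, for the cuspidal support given by $T$. The groups $H_*^T(Z_{D,C})$ are the matrix entries of the geometric form of the graded Hecke algebra of $H$ at the central character $\lambda$, compare \cite[Chapter 8]{ChGi}. We will not need that identification, since we construct their action directly.

The $T$-fixed points of $X_C$ are the $uB_C$ with $u\in W_\lambda$. Localization gives an injection
\begin{equation}\label{eq:nil}
H_*^T(X_C)\to\cK\rtimes W_\lambda,\qquad \sum\nolimits_u a_u[uB_C]\mapsto\sum\nolimits_u a_u u .
\end{equation}
Its image is the nil Hecke algebra, generated by $\C[\mf t]$ and the $\partial_\beta$ \cite{KoKu}. In particular the image stabilizes $\cO$. Let
\[
\iota\colon H_*^T(Z_{D,C})\to H_*^T(V_D\times X_C)\cong H_*^T(X_C)\subset\cK\rtimes W_\lambda
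\]
be the pushforward, followed by the Gysin restriction to $\{0\}\times X_C$.

\begin{prop}\label{prop:action}
For all $x\in H_*^T(Z_{D,C})$ we have $\iota(x)\,\cW_C\subset\cW_D$.
\end{prop}
\begin{proof}
For $u\in W_\lambda$, let $\Phi_u$ be the set of roots that are positive on $uC$ and negative on $D$. Let $\ell(u)$ be the number of $\beta\in\Phi_u$ with $\beta(\lambda)=0$. This is the dimension of the $B_D$-orbit of $uB_C$ in $X_C$. Put
\[
c_u=\prod_{\beta\in\Phi_u,\ \beta(\lambda)=1}\beta\ \ \Big/\prod_{\beta\in\Phi_u,\ \beta(\lambda)=0}\beta .
\]
Over that orbit, $Z_{D,C}$ is a vector bundle with fibre $V_D\cap V_{uC}$. So the classes $y_u$ of the closures of these bundles form a $\C[\mf t]$-basis of $H_*^T(Z_{D,C})$. The weights of $V_D/(V_D\cap V_{uC})$ are the $-\beta$ with $\beta\in\Phi_u$ and $\beta(\lambda)=1$. Localization at $uB_C$ therefore gives
\begin{equation}\label{eq:triangular}
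\iota(y_u)\in\pm c_u\,u+\sum\nolimits_{\ell(u')<\ell(u)}\cK u'.
\end{equation}

We construct a second basis. Choose a minimal gallery $uC=D_0,\ldots,D_n=D$. Let $\beta_j$ be the root that is positive on $D_{j-1}$ and negative on $D_j$. Put
\[
t_j=\beta_j\ \text{ if }\beta_j(\lambda)=1,\qquad t_j=\partial_{\beta_j}\ \text{ if }\beta_j(\lambda)=0,\qquad t_j=1\ \text{ otherwise}.
\]
By Lemma \ref{lem:lattices}, the operator $t_n\cdots t_1u$ maps $\cW_C$ into $\cW_D$.

We claim that $t_j\cdots t_1u\in\iota\big(H_*^T(Z_{D_j,C})\big)$ for all $j$. For $j=0$, take the class of $V_{uC}\times\{uB_C\}$. For the induction step there are four cases.
\begin{itemize}
\item If $\beta_j(\lambda)=1$, then $V_{D_{j-1}}$ is a hyperplane in $V_{D_j}$, with normal weight $-\beta_j$. Pushforward multiplies $\iota$ by $\pm\beta_j$.
\item If $\beta_j(\lambda)=-1$, then $V_{D_j}$ is a hyperplane in $V_{D_{j-1}}$. Gysin restriction leaves $\iota$ unchanged.
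\item If $\beta_j(\lambda)=0$, then $V_{D_j}=V_{D_{j-1}}$ is stable under the minimal parabolic subgroup of $H_0$ for $\beta_j$. That group acts on $Z_{D_j,C}$, so $\partial_{\beta_j}$ acts on its $T$-equivariant homology \cite[\S6]{Bri}, compatibly with $\iota$.
\item Otherwise $Z_{D_j,C}=Z_{D_{j-1},C}$.
\end{itemize}
This proves the claim. Write $t_n\cdots t_1u=\iota(x_u)$.

Now expand every $\partial_{\beta_j}$ as $\beta_j^{-1}-\beta_j^{-1}s_{\beta_j}$. Taking the first term each time gives $c_uu$. Any other choice folds the gallery along at least one wall of $W_\lambda$, and so gives a multiple of some $u'$ with $\ell(u')<\ell(u)$. Comparison with \eqref{eq:triangular} shows that
\[
x_u\in\pm y_u+\sum\nolimits_{\ell(u')<\ell(u)}\C[\mf t]\,y_{u'}.
\]
Hence the $x_u$ also form a $\C[\mf t]$-basis of $H_*^T(Z_{D,C})$, and the proposition holds for them.
\end{proof}

\subsection{Restriction to a subtorus} \

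For a linear subspace $\mf s\subset\mf t$, let $\cW_C|_{\mf s}$ be the set of functions on $G$ obtained by restricting the values of the elements of $\cW_C$ to $\mf s$. The next result is the source of all cancellations of poles in this paper.

\begin{thm}\label{thm:restrict}
Let $C,D$ be Weyl chambers, let $e\in V_C\cap V_D$ and let $S\subset T$ be a subtorus with Lie algebra $\mf s$. Assume that
\begin{itemize}
\item $V_D$ lies in the closure of the orbit $O=\Ad(H_0)e$;
\item $S$ is central in a maximal reductive subgroup $A$ of $Z_{H_0}(e)$.
\end{itemize}
Then $\cW_C|_{\mf s}\subset\cW_D|_{\mf s}$.
\end{thm}
\begin{proof}
The base point $B_C$ lies in $X_{C,e}$ and is fixed by $S$. The group $A$ acts on $H_*^S(X_{C,e})$ through $\pi_0(A)$. Let $y_0$ be the average of the translates of the class $[B_C]$. The group $A$ is contained in the connected group $Z_{H_0}(S)$, so it acts trivially on $H_*^S(X_C)$. Hence the pushforward of $y_0$ to $H_*^S(X_C)$ equals $[B_C]$.

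By \eqref{eq:odd}, $X_{C,e}$ is equivariantly formal. As $S$ is central in $A$, the restriction $H^*_{A^\circ}(\mathrm{pt})\to H_S^*(\mathrm{pt})$ is surjective. Therefore $H_*^{A^\circ}(X_{C,e})\to H_*^S(X_{C,e})$ is surjective. Averaging over $\pi_0(A)$, we can lift $y_0$ to
\[
y\in H_*^A(X_{C,e})=H_*^{Z_{H_0}(e)}(X_{C,e}).
\]

Next we extend $y$ to a class on $Z_{D,C}$. Put $\tilde V_C=H_0\times^{B_C}V_C$. It maps properly to $V$, with fibres $X_{C,e'}$, and
\[
H_*^T(Z_{D,C})=H_*^{H_0}(\tilde V_D\times_V\tilde V_C).
\]
By the first assumption, the image of $\tilde V_D$ is the closure of $O$. The part of $\tilde V_D\times_V\tilde V_C$ over the orbit of a point $e'$ has equivariant homology
\[
H_*^{Z_{H_0}(e')}(X_{D,e'}\times X_{C,e'}),
\]
which lies in even degrees by \eqref{eq:odd}. There are finitely many orbits. So the long exact sequences for this stratification show that restriction to the open part over $O$ is surjective.

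Over $O$ the map $\tilde V_D\to V$ is a fibre bundle with smooth fibre $X_{D,e}$. Choose $x\in H_*^T(Z_{D,C})$ whose restriction over $O$ is $[X_{D,e}]\times y$. On $V_D\cap O$, which is open in $V_D$, the class $x$ is the pullback of the class on $H_0\times^{Z_{H_0}(e)}X_{C,e}$ defined by $y$. So the $S$-equivariant Gysin restriction of $x$ to the fibre over $e\in V_D$ is $y_0$.

The isomorphism $H_*^S(V_D\times X_C)\cong H_*^S(X_C)$ can be computed by Gysin restriction at any $S$-fixed point of $V_D$, since all these restrictions are inverse to the flat pullback. Using $e$ instead of $0$, we find that the image of $\iota(x)$ in $H_*^S(X_C)$ is $[B_C]$.

Let $I\subset\C[\mf t]$ be the ideal of $\mf s$. The kernel of $H_*^T(X_C)\to H_*^S(X_C)$ is $I\cdot H_*^T(X_C)$, and $[B_C]$ corresponds to $1$ under \eqref{eq:nil}. Thus
\[
\iota(x)-1\in I\cdot H_*^T(X_C).
\]
Take $W\in\cW_C$. As $H_*^T(X_C)$ stabilizes $\cO$, the function $\iota(x)W-W$ takes values in $I\cO$. So $W$ and $\iota(x)W$ agree on $\mf s$. By Proposition \ref{prop:action}, $\iota(x)W\in\cW_D$.
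\end{proof}

\section{Intertwining operators}\label{sec:intertwining}

\subsection{Tempered representations} \

Let $\sigma$ be an irreducible generic tempered representation of a Levi subgroup $M$. We write its supercuspidal support as $(M_0,\tau_\mu)$, with $\tau$ unitary and $\mu$ real. Then $\tau$ is generic. Since $\sigma$ has unitary central character, $\mu$ is orthogonal to $\mf a_M^*$. Choose a parabolic subgroup $Q$ of $M$, with Levi factor $M_0$, such that $\beta(\mu)\leq0$ for all $\beta\in R^M\cap\Sigma(Q)$.

Part (a) of the next lemma is known from \cite{HeOp}, and part (b) is a form of the temperedness criterion from \cite{KaLu}. Both follow quickly from Section \ref{sec:Hecke}.

\begin{lem}\label{lem:triple}
\enuma{
\item $\sigma$ is a quotient of $I_Q^M(\tau_\mu)$.
\item There is an $\mf{sl}_2$-triple $(e,h,f)$ in $\mf h^M$ with $h=-2\mu$.
}
\end{lem}
\begin{proof}
We apply Section \ref{sec:Hecke} to the group $M$, with $\lambda=\mu$. For any $Q'$, the space $\cW_{Q'}|_0$ is a nonzero quotient of $I_{Q'}^M(\tau_\mu)$.

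(a) There exists a $Q'$ such that $\sigma$ is a quotient of $I_{Q'}^M(\tau_\mu)$. By uniqueness of Whittaker functionals, $\cW_{Q'}|_0$ is then the Whittaker model of $\sigma$. Along a minimal gallery from $Q'$ to $Q$, every root $\beta$ that turns negative satisfies $\beta(\mu)\geq0$. So Lemma \ref{lem:lattices}.c gives $\cW_Q\subset\cW_{Q'}$. Hence $\cW_Q|_0$ is also the Whittaker model of $\sigma$.

(b) Let $D$ be the Weyl chamber of $Q$. Then $V_D=V$. Take $e$ in the open $H_0$-orbit in $V$, and complete it to an $\mf{sl}_2$-triple with $h\in\mf h_0$. After conjugation by $H_0$ we may assume that $h\in\mf t$. The real element $\nu_0=\mu+h/2$ commutes with the triple, so it is orthogonal to $h=[e,f]$.

Choose $Q''$ such that the closure of its chamber contains $\nu_0-\epsilon\mu$ for all small $\epsilon>0$. Let $C$ be the corresponding Weyl chamber. Every root $\beta$ that occurs in $e$ satisfies $\beta(\nu_0)=0$ and $\beta(\mu)=-1$, so $e\in V_C$. Theorem \ref{thm:restrict} with $S=1$ gives $\cW_{Q''}|_0\subset\cW_Q|_0$. Therefore $\sigma$ is a quotient of $I_{Q''}^M(\tau_\mu)$.

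By Casselman's criterion \cite[\S III.2]{Wal}, applied to the contragredient of $\sigma$, $\mu$ has non-positive inner product with every element of the closed chamber of $Q''$. Thus $0\geq(\mu,\nu_0)=(\nu_0,\nu_0)$, and $\nu_0=0$.
\end{proof}

Suppose now that $P=MN$ is maximal. Let $\mf u_i\subset\mf h$ be the sum of the root spaces for the $\beta\in R$ that restrict to $ib_1$ on $\mf a_M^*$. It is a representation of the $\mf{sl}_2$ from Lemma \ref{lem:triple}.b. We write $J(s)=J_{\bar P|P}(\sigma_z)$ with $s=b_1(z)$, and similarly for $\tilde J$.

\begin{thm}\label{thm:tempered}
Let $P$ be maximal and let $\sigma$ be generic and tempered.
\enuma{
\item $\tilde J(s)$ is holomorphic and nonzero at every $s\in\C$.
\item The order of the pole of $J(s)$ at $s_0\in\R$ equals the sum, over $i$, of the multiplicity in $\mf u_i$ of the irreducible $\mf{sl}_2$-representation with highest weight $-2is_0$.
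}
\end{thm}
\begin{proof}
(a) Twisting $\sigma$ by a unitary unramified character, we reduce to real points $s_0$.

For $s_0>0$, $J(s)$ is holomorphic and nonzero at $s_0$ \cite[\S IV.2]{Wal}, and the L-factors are units by (F4). On the imaginary axis, $\prod_iL(1+is,\sigma,r_i)\tilde J(s)$ is unitary up to a unit \cite[Theorem 7.9]{Sha3}. With (F4) that settles the case $s_0=0$.

Suppose that $s_0<0$, and take $\nu\in\mf a_M^*$ with $b_1(\nu)=s_0$. We apply Section \ref{sec:Hecke} to $G$, with
\[
\lambda=\mu+\nu=-h/2+\nu .
\]
Let $C$ and $D$ be the Weyl chambers of $QN$ and $Q\bar N$. Let $\mf p\subset\mf h$ be the sum of the eigenspaces of $\ad(\nu)$ with eigenvalues $\geq0$. The centralizer of $\nu$ in $\mf h$ is $\mf h^M$, and the roots with $\beta(\nu)>0$ are those in $\Sigma(Q\bar N)\setminus R^M$. By the choice of $Q$,
\[
V_D=V\cap\mf p,\qquad e\in V\cap\mf h^M\subset V_C\cap V_D .
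\]

Consider the eigenspace of $\ad(\nu)$ with eigenvalue $n\geq0$. It is an $\mf{sl}_2$-representation. Its intersection with $\mf h_0$ is its $h$-weight space of weight $2n$, and its intersection with $V$ is its $h$-weight space of weight $2n+2$. Since $n\geq0$, $\ad(e)$ maps the former onto the latter. Hence
\[
[\mf h_0\cap\mf p,e]=V\cap\mf p=V_D .
\]
So the parabolic subgroup of $H_0$ with Lie algebra $\mf h_0\cap\mf p$ has a dense orbit in $V_D$, namely that of $e$. This is the first condition of Theorem \ref{thm:restrict}.

Let $S\subset T$ be the subtorus with Lie algebra $\mf s=\mf a_M^*\otimes\C$. It centralizes $\mf h^M$. The group $A=Z_{H_0}(e,h)$ is a maximal reductive subgroup of $Z_{H_0}(e)$, and it contains $S$. It centralizes $\nu=\lambda+h/2$, so it lies in the Levi subgroup $Z_H(\nu)=Z_H(S)$. This is the second condition. We conclude that
\begin{equation}\label{eq:inclusion}
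\cW_C|_{\mf s}\subset\cW_D|_{\mf s}.
\end{equation}

By Lemma \ref{lem:triple}.a there are surjections $I_{QN}^G(\tau_{\lambda+z})\to I_P^G(\sigma_{\nu+z})$, which depend holomorphically on $z\in\mf s$. The pullback of $\Omega_P$ vanishes nowhere, so it is a unit times $\Omega_{QN}$. Hence $\cW_C|_{\mf s}$ consists precisely of the Whittaker functions of the holomorphic sections of $I_P^G(\sigma_{\nu+z})$. The same goes for $D$ and $\bar P$.

Let $\varphi$ be a holomorphic section of $I_P^G(\sigma_{\nu+z})$ near $z=0$. By \eqref{eq:inclusion} there is a holomorphic section $\varphi'$ of $I_{\bar P}^G(\sigma_{\nu+z})$ with the same Whittaker function. By (F1) and (F3), up to a unit,
\begin{equation}\label{eq:whittaker}
\Omega_{\bar P}\circ\tilde J(s)=\prod\nolimits_iL(1-is,\sigma,r_{-ib_1})^{-1}\,\Omega_P .
\end{equation}
By (F4) the product is a unit near $s_0$. For $z$ in a dense open set, $I_{\bar P}^G(\sigma_{\nu+z})$ is irreducible, and there a vector is determined by its Whittaker function. Hence $\tilde J(s)\varphi$ is a unit times $\varphi'$, and $\tilde J(s)$ is holomorphic at $s_0$. By \eqref{eq:whittaker} it is nonzero at $s_0$.

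(b) By (F2) and \eqref{eq:gamma}, a summand of $\mf u_i$ with highest weight $k$ contributes
\[
\prod_{j=0}^k\frac{s+k/2-j}{s+k/2-j-1}=\frac{s+k/2}{s-k/2-1}
\]
to the real zeros and poles of $\gamma(s,\sigma,r_i)$. These zeros are $\leq0$ and these poles are $\geq1$, so nothing cancels. By (F3) the summand contributes a simple pole at $-k/2$ to $L(s,\sigma,r_i)$. Now apply (a).
\end{proof}

\subsection{Generic representations} \

A maximal parabolic subgroup over a number field need not remain maximal over a completion. We therefore formulate the general result for arbitrary parabolic subgroups.

\begin{thm}\label{thm:generic}
Let $P=MN$ and $P'=MN'$ be parabolic subgroups of $G$, and let $\sigma$ be any irreducible generic representation of $M$.
\enuma{
\item $\tilde J_{P'|P}(\sigma_z)$ is an entire function of $z$.
\item It is nonzero at $z_0$ if $L(1+b(z_0),\sigma,r_b)$ is finite for all $b\in\Sigma(P'|P)$.
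}
\end{thm}
\begin{proof}
Write $\sigma=I_Q^M(\sigma_{0,\mu})$ as in (F5). Then
$\tilde J_{P'|P}(\sigma_z)=\tilde J_{QN'|QN}(\sigma_{0,\mu+z})$,
and the condition in (b) for the left hand side is the same as for the right hand side. So we may assume that $\sigma$ is tempered.

(a) By the product formula, $\tilde J_{P'|P}$ is a composition of operators for adjacent parabolic subgroups. Each of those is induced from an operator for a maximal parabolic subgroup of a Levi subgroup of $G$. Apply Theorem \ref{thm:tempered}.a.

(b) We follow \cite{Zha}. For parabolic subgroups $P_1,P_2$ with Levi factor $M$ we put
\[
N_{P_2|P_1}(z)=\prod\nolimits_{b\in\Sigma(P_2|P_1)}L(1+b(z),\sigma,r_b)\,\tilde J_{P_2|P_1}(\sigma_z).
\]
By (F1) and (F3), these operators preserve, up to units, the rescaled functionals
\[
\prod\nolimits_{b\in\Sigma(P_1)}L(1+b(z),\sigma,r_b)\,\Omega_{P_1}(z).
\]
With generic irreducibility it follows that $N_{P_3|P_2}N_{P_2|P_1}$ is a unit times $N_{P_3|P_1}$, for all $P_1,P_2,P_3$. By (a) and (F4), $N_{P_2|P_1}$ is holomorphic at $z_0$ whenever $\Re\,b(z_0)\geq0$ for all $b\in\Sigma(P_2|P_1)$.

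Choose $P_+$ with $\Re(z_0)$ in its closed chamber, and let $P_-$ be its opposite. Up to a unit,
\begin{equation}\label{eq:zhang}
N_{P_-|P_+}=N_{P_-|P'}\,N_{P'|P}\,N_{P|P_+}.
\end{equation}
The outer factors on the right are holomorphic at $z_0$, because they involve only weights in $\Sigma(P_+)$. The middle factor is holomorphic at $z_0$ by (a) and the assumption.

It remains to see that the left hand side is nonzero at $z_0$. Let $P''$ be obtained from $P_+$ by reversing the weights with $\Re\,b(z_0)>0$. Then $N_{P''|P_+}(z_0)$ is a nonzero multiple of the intertwining operator from the Langlands classification, for a nonzero tempered representation. So it is nonzero. The operators $N_{P_-|P''}$ and $N_{P''|P_-}$ involve only weights with $\Re\,b(z_0)=0$. Both are holomorphic at $z_0$, and hence both are invertible there. Thus \eqref{eq:zhang} is nonzero at $z_0$, and so is $\tilde J_{P'|P}(\sigma_{z_0})$.
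\end{proof}

\section{Automorphic L-functions}\label{sec:global}

Let $\mathcal G$ be a quasi-split connected reductive group over a number field, and let $\mathcal M$ be a Levi factor of a maximal parabolic subgroup. Let $\pi$ be a globally generic unitary cuspidal automorphic representation of $\mathcal M$. We write $L(s,\pi,r_i)$ for the product of the local factors over all places, and $L_\fin(s,\pi,r_i)$ for the product over the finite places.

Let $\mathcal S$ be any finite set of places that contains the archimedean places and all places where the data are ramified. We abbreviate the partial L-functions to $L_i^{\mathcal S}(s)$. They are meromorphic on $\C$, and they are holomorphic and nonzero for $\Re(s)\gg0$. We recall the following facts from \cite{Sha2,Sha3,Sha4}.

\begin{enumerate}[(G1)]
\item On vectors that are spherical outside $\mathcal S$, the global intertwining operator is
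\[
J_\pi(s)=c^{\mathcal S}(s)\bigotimes\nolimits_{v\in\mathcal S}J_v(s),\qquad c^{\mathcal S}(s)=\prod\nolimits_i L_i^{\mathcal S}(is)/L_i^{\mathcal S}(1+is).
\]
No $J_v(s)$ has a zero: at every point, some matrix coefficient has a pole or a nonzero value.
\item In the half-plane $\Re(s)\geq0$, the poles of $J_\pi(s)$ and of the Eisenstein series lie on a bounded horizontal segment, independent of the vector \cite[IV.1.11 and IV.3.12]{MoWa2}.
\item The Whittaker coefficient of the Eisenstein series is $\prod_iL_i^{\mathcal S}(1+is)^{-1}$ times an entire function. By a choice of vector, that function can be made nonzero at any given point.
\item For $i\geq2$, the pair $(\pi,r_i)$, with its local factors, occurs as the pair $(\pi,r_1)$ for another quasi-split group, with a smaller value of $m$ \cite[\S4]{Sha3}.
\item $L(s,\pi,r_i)$ equals $L(1-s,\tilde\pi,r_i)$ times a unit \cite[Theorem 7.7]{Sha3}.
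\end{enumerate}
The next lemma is known, see \cite{Sha2,GeLa}. We include its short proof.

\begin{lem}\label{lem:partial}
Each $L_i^{\mathcal S}(s)$ has finitely many zeros and poles in $\Re(s)\geq1$.
\end{lem}
\begin{proof}
By (G4) and induction on $m$ we may assume this for $i\geq2$. By (G1) and (G2), $c^{\mathcal S}(s)$ has finitely many poles in $\Re(s)\geq0$. So $L_1^{\mathcal S}(s)/L_1^{\mathcal S}(1+s)$ has finitely many poles in $\Re(s)\geq1$. Starting from $\Re(s)\gg0$ and moving left in steps of $1$, we get the same for $L_1^{\mathcal S}(s)$.

By (G2) and (G3), $\prod_iL_i^{\mathcal S}(1+is)$ has finitely many zeros in $\Re(s)\geq0$. The factors with $i\geq2$ have finitely many poles there. So $L_1^{\mathcal S}(1+s)$ has finitely many zeros there.
\end{proof}

The normalized intertwining operator at $v$ is, up to a unit,
\[
N_v(s)=\prod\nolimits_iL(1+is,\pi_v,r_i)\,\tilde J_v(s).
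\]

\begin{thm}\label{thm:global}
\enuma{
\item For every finite place $v$ and every $i$, $L(s,\pi_v,r_i)$ is holomorphic for $\Re(s)\geq1$.
\item For every finite place $v$, $N_v(s)$ is holomorphic and nonzero for $\Re(s)\geq0$.
\item Each $L(s,\pi,r_i)$ has finitely many poles in $\C$.
}
\end{thm}
\begin{proof}
(a) By (G4) and induction on $m$, we may assume the statement for $i\geq2$. Suppose that it fails for $i=1$, and include $v$ in $\mathcal S$. Let $s_0$ be a pole of $L(s,\pi_v,r_1)$ with maximal real part, so $\Re(s_0)\geq1$. Then all the factors $L(1+is_0,\pi_v,r_i)$ are finite. By Theorem \ref{thm:generic}, $\tilde J_v(s)$ is holomorphic and nonzero at $s_0$. Local L-factors have no zeros, so $J_v(s)$ has a pole at $s_0$.

The function $L(s,\pi_v,r_1)$ is periodic in the imaginary direction, so this applies to infinitely many points $s_0$ on one vertical line. By Lemma \ref{lem:partial}, $c^{\mathcal S}(s)$ vanishes at only finitely many of them. By (G1), $J_\pi(s)$ has a pole at all the others. That contradicts (G2).

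(b) By (a), the factors $L(1+is,\pi_v,r_i)$ are units for $\Re(s)\geq0$. Apply Theorem \ref{thm:generic}.

(c) By (G4) it suffices to consider $i=1$. We rewrite (G1) as
\[
J_\pi(s)=\prod_i\frac{L_\fin(is,\pi,r_i)}{L_i^{\mathcal S}(1+is)}\ \bigotimes_{v\in\mathcal S,\ v\nmid\infty}\tilde J_v(s)\otimes\bigotimes_{v\mid\infty}J_v(s).
\]
By (a), (b) and (G1), none of the local operators has a zero in $\Re(s)\geq0$. So by (G2) the scalar factor has finitely many poles in that half-plane.

By Lemma \ref{lem:partial}, its denominator has finitely many poles there. By the same lemma, $L_\fin(is,\pi,r_i)$ has finitely many zeros in $\Re(s)\geq1/2$ when $i\geq2$. Hence $L_\fin(s,\pi,r_1)$ has finitely many poles in $\Re(s)\geq1/2$. The archimedean factors are products of Gamma functions, which have finitely many poles in any right half-plane. So $L(s,\pi,r_1)$ has finitely many poles in $\Re(s)\geq1/2$. The same holds for $\tilde\pi$, and (G5) takes care of $\Re(s)\leq1/2$.
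\end{proof}

\section{Examples}\label{sec:examples}

\subsection{Steinberg representations} \

Let $G$ be split and let $\sigma$ be the Steinberg representation of $M$. Then $\tau$ is the trivial character of a maximal torus, we can take $H=G^\vee$, and $e$ is regular nilpotent in $\mf h^M$.

Take $G$ of type $G_2$, and take the maximal parabolic subgroup for which $\dim\mf u_1=4$ and $\dim\mf u_2=1$. Both spaces are irreducible under $\mf{sl}_2$. By Theorem \ref{thm:tempered}.b, the real poles of $J(s)$ are simple and lie at $-3/2$ and $0$. There is no pole at $-1/2$, although one of the rank one factors of $J(s)$ has one.

Take $G$ of type $E_8$ and $M$ of type $E_7$. Then $\mf u_1$ has dimension $56$, with $\mf{sl}_2$-summands of dimensions $28$, $18$ and $10$, while $\dim\mf u_2=1$. The factorization into rank one operators allows triple poles at $-1/2,-3/2,\ldots,-9/2$, and poles at all further half-odd integers down to $-27/2$. By Theorem \ref{thm:tempered}.b the real poles of $J(s)$ are simple, and they lie exactly at
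\[
0,\qquad -9/2,\qquad -17/2,\qquad -27/2 .
\]

\subsection{L-functions from $E_8$} \

Let $\mathcal G$ be split of type $E_8$. For the maximal Levi subgroups of types $E_7$, $D_7$ and $A_7$, the representation $r_1$ is respectively the $56$-dimensional representation, a half-spin representation of dimension $64$, and a twist of the exterior cube of the standard representation of $\mathrm{GL}_8(\C)$.

Theorem \ref{thm:global} shows that, for every globally generic unitary cuspidal representation of one of these Levi subgroups, the completed L-function attached to $r_1$ has finitely many poles. No condition is imposed on the ramification of the representation.

\end{document}
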